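# Orthogonality catastrophe for a moving particle of arbitrary mass in a one dimensional Fermi gas

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the spectral properties of a particle of arbitrary finite mass weakly coupled to $N$ fermions in one dimension, without using the Bethe ansatz. The interaction $U$ may have either sign, and the total momentum is any subsonic momentum below $k_F$. We prove that the quasiparticle weight is $Z=N^{-\beta}(1+O(|U|^{1/4}))$, uniformly in $N$. The exponent is the sum of two squared phaseshifts, given exactly by derivatives of the ground state energy, as predicted by Kamenev and Glazman. We also prove that, in the thermodynamic limit, the spectral weight within $\omega$ of the threshold lies between two constant multiples of $\omega^\beta$.

## 1. Introduction

A foreign particle in a Fermi gas models the hole created in optical absorption, the reversed spin in a ferromagnet and the polaron of cold atom experiments. For a fixed particle, Anderson found that the ground states with and without interaction become orthogonal [1], and Nozières and De Dominicis obtained the associated threshold singularities [2]. Rigorous bounds for this one-body problem are given in Ref. [3]. In one dimension the catastrophe is expected to survive the recoil of the particle [4,5].

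Exact results for a mobile particle rest on the Bethe ansatz, which requires equal masses [6,7]. Castella and Zotos used it to obtain $Z\sim N^{-\beta}$ at zero momentum, found the same exponent in the spectral function, and left the other masses open [8]. The equal mass theory now includes a Fredholm determinant for the Green's function [9], results at finite momentum [10], and the asymptotics of $Z$ for attraction [11,12].

For unequal masses, Castella studied $\beta$ perturbatively and numerically [13]. Kamenev and Glazman expressed it, at any momentum, through derivatives of the energy of the particle [14] (see also Refs. [15,16]). Their starting point is a postulated effective Hamiltonian with a linear coupling to phonons. To our knowledge their formula has not been proved for a microscopic model that is not integrable.

In this work we prove it for the model of Ref. [8], for every finite mass and at nonzero momentum, provided the coupling is weak enough. The exponent itself is exact and is not expanded in the coupling. We obtain upper and lower bounds, both for $Z$ and for the integrated spectral function.

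We use the boson representation of free fermions [17] and two ideas from the infrared problem of the Nelson model: the pull-through formula for the soft cloud [18] and an induction on an infrared cutoff [19]. Here the cutoff acts on the fermion currents, and the source of the cloud is identified by moving one Fermi point.

Section 2 presents the model, the results and three estimates whose proofs are in the appendix. Section 3 treats the orthogonality catastrophe and section 4 the spectral function.

## 2. Model

### 2.1 Hamiltonian and results

We consider $N$ fermions of unit mass and a particle of mass $M$ on a ring of length $L$, with $N$ odd:

$$-\frac12\sum_{i=1}^N\frac{\partial^2}{\partial x_i^2}-\frac1{2M}\frac{\partial^2}{\partial x_0^2}+U\sum_{i=1}^N\delta(x_i-x_0).\tag{1}$$

We choose units with $k_F=\pi N/L=1$. In the frame of the particle, at total momentum $Q$, the Hamiltonian is

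$$H=\frac{(Q-P)^2}{2M}+H_0+U\rho .\tag{2}$$

Here $P$ is the momentum of the fermions, $H_0$ is their kinetic energy measured from the Fermi sea $\Omega$, and $\rho$ is their density at the origin. We allow any real $Q$.

Let $E_N(Q,U)$ be the lowest eigenvalue, $\Psi$ a normalized ground state, and $\bar H=H-E_N$. The spectral function $A(Q,\omega)$ is the spectral measure of $H$ in $\Omega$. We study

$$Z_N=|\langle\Omega,\Psi\rangle|^2,\qquad I_N(\omega)=\|\mathbf 1(\bar H\le\omega)\,\Omega\|^2 ,\tag{3}$$

so that $I_N(\omega)$ is the weight of $A$ within $\omega$ of the threshold.

**Theorem.** Let $M>0$ and $0\le Q_*<\min(1,M)$. There are positive constants $U_0,N_0,c,C$ such that the following holds for $|Q|\le Q_*$, $0<|U|\le U_0$ and odd $N\ge N_0$.

(i) The limit $E=\lim E_N$ exists and is differentiable in $Q$ and $U$. Restore $k_F$ through $E(k_F,Q,U)=k_F^2E(Q/k_F,U/k_F)$, put $V=\partial E/\partial Q$, and define

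$$\frac{\delta_\pm}{\pi}=-\frac{\partial E/\partial k_F\pm(Q-MV)}{2(k_F\mp V)},\qquad \beta=\Big(\frac{\delta_+}\pi\Big)^2+\Big(\frac{\delta_-}\pi\Big)^2 .\tag{4}$$

Then $\beta>0$, since

$$\delta_\pm=-\frac{U}{2(k_F\mp Q/M)}\big(1+O(|U|^{1/4})\big).\tag{5}$$

(ii) The ground state is nondegenerate, and

$$|N^{\beta}Z_N-1|\le C|U|^{1/4}.\tag{6}$$

(iii) For $0\le\omega\le1$,

$$c\,(\omega+1/N)^\beta\le I_N(\omega)\le C\,(\omega+1/N)^\beta .\tag{7}$$

We fix $Q_1$ with $Q_*<Q_1<\min(1,M)$. All constants, including those implied by $\lesssim$, depend only on $M$ and $Q_*$. The estimates of this section, of section 3.1 and of the appendix hold for $|Q|\le Q_1$ and small $|U|$.

### 2.2 Right and left movers

To obtain exact boson operators we add a filled auxiliary band. Let $w(p)$ be the function of period 2 equal to $p-p^2/2$ on $[0,2]$. It is even and subadditive. We fix two smooth real functions:

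- $g$ vanishes for $k\le-1/2$, equals 1 for $k\ge 1/2$, and satisfies $g(k)^2+g(-k)^2=1$.
- $h$ equals $(k^2-1)/2$ for $k\ge-1/2$ and $-k^2$ for $k\le-3$. It satisfies $h\le-1/4$ for $k\le0$, and $|h(k)|\ge w(k-1)$ everywhere.

We introduce two species $c_{r,k}$, with $r=\pm$ and $k\in(2\pi/L)\mathbb Z$, whose levels $k<1$ are filled in $\Omega$. With $n_{r,k}$ the occupation number minus its value in $\Omega$, we set

$$H_0=\sum_{r,k} h(k)\,n_{r,k},\qquad P=\sum_{r,k} rk\,n_{r,k},\qquad N_r=\sum_k n_{r,k},\tag{8}$$

and $\rho=\psi^\dagger\psi$, where $\psi=\psi_+[g]+\psi_-[g]$ and $\psi_r[f]=L^{-1/2}\sum_kf(k)c_{r,k}$.

The physical fermion of momentum $k$ is $g(k)c_{+,k}+g(-k)c_{-,-k}$. The orthogonal combination does not enter $\psi$. Its holes are conserved and each costs at least $1/4$. We work in the sector $N_++N_-=0$, where the states without such auxiliary holes are those of the original problem.

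Let $a_j$, $j=(r,k)$, annihilate a particle if $k>1$ and a hole if $k<1$. Then $H_0=\sum|h_j|a_j^\dagger a_j$, with $|h_j|=|h(k)|\gtrsim|k-1|$. We put

$$W=1+H_0+P^2,\qquad \|\Phi\|_\pm=\|W^{\pm1/2}\Phi\|.$$

The anticommutation relations for $k\le2$ and the Schwarz inequality for $k>2$ give $\|\psi_r[g]\Phi\|\lesssim\|(1+H_0)^{1/2}\Phi\|$. In particular $\rho\lesssim1+H_0$.

Each excitation has momentum $\pm(k-1)$ plus an odd integer, and their number is even. Subadditivity therefore gives $H_0\ge w(P)$. There is $b>0$ such that, for all real $p$,

$$\frac{(Q-p)^2}{2M}+(1-b)\,w(p)\ge\frac{Q^2}{2M}+bp^2 .\tag{9}$$

Indeed $\big(w(p)+p^2/2M-Q_1p/M\big)/p$ is linear on $[0,2]$ and positive at both ends. Beyond $p=2$ it is positive and grows linearly. With $\Omega$ as a trial state we obtain

$$|E_N-Q^2/2M|\lesssim|U|,\qquad c(H_0+P^2)-C|U|\le\bar H\le CW .\tag{10}$$

The ground state thus has no auxiliary hole. Moreover $|P|\lesssim w(P)+P^2$ and $|P-2N_+|\lesssim H_0$. With $v=(Q-P)/M$ the velocity of the particle, it follows that

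$$|P|+|N_r|\lesssim H_0+P^2\lesssim\bar H+|U|,\qquad 1\mp v\ge c-C\bar H .\tag{11}$$

### 2.3 Currents

For $q>0$ we put $n_q=Lq/2\pi$ and

$$B_{r,q}=\sum_kc^\dagger_{r,k-q}c_{r,k},\qquad D_{r,q}=B_{r,q}-N_r .\tag{12}$$

We use the following standard facts [17]. The $B_{r,q}/\sqrt{n_q}$ are boson annihilation operators which commute with $N_\pm$. Each sector of fixed $N_\pm$ is their Fock space, with vacuum $\Omega$ when $N_\pm=0$. Finally Kronig's identity holds:

$$\sum_k(k-1)\,n_{r,k}=\frac{2\pi}L\Big(\sum_{q>0}B_{r,q}^\dagger B_{r,q}+\tfrac12N_r^2\Big).\tag{13}$$

The $D_{r,q}$ have the same commutators as the $B_{r,q}$, and annihilate $\Omega$. The subtraction of $N_r$ makes their commutator with $\rho$ of order $q$.

We omit the index $r$ when possible. Using $B_qP=(P+rq)B_q$ we find

$$D_qH=\Big(H+q(1-rv)+\frac{q^2}{2M}\Big)D_q+qT_q,\tag{14}$$

$$T_q=\Big(1-rv+\frac q{2M}\Big)N_r+F_q+UY_q .\tag{15}$$

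The last two terms come from the curvature of the band and from the interaction:

$$F_q=\sum_kf_q(k)\,c^\dagger_{r,k-q}c_{r,k},\qquad f_q(k)=\frac{h(k)-h(k-q)}q-1,$$

$$Y_q=\psi_r[g_{-q}]^\dagger\psi+\psi^\dagger\psi_r[g_q],\qquad g_q(k)=\frac{g(k)-g(k-q)}q .$$

At $q=0$ the quotients become derivatives and $F_0$ is normal ordered. Since $g_q$ has compact support, $\|Y_q\Phi\|_-\lesssim\|\Phi\|_+$ and $\|(Y_q-Y_0)\Phi\|_-\lesssim q\|\Phi\|_+$.

We fix a small constant $q_0$ and divide $(0,q_0]$ into bands $(x,2x]$, with $x=q_0/2,q_0/4,\dots$ For a family of vectors $\chi_q$ we write

$$\|\chi_q\|_x^2=\sum_{x<q\le2x}\frac{\|\chi_q\|^2}{n_q},\tag{16}$$

and $\|\chi_q\|_{x,-}$ for the same sum formed with $\|\cdot\|_-$. Note that $\sum_{x<q\le2x}1/n_q\lesssim1$.

The appendix establishes three estimates:

$$|E_N-E_{N'}|\lesssim N^{-1/5}\qquad(N'\ge N),\tag{17}$$

$$\|F_q\Phi\|_{x,-}+\|F_0\Phi\|_-\lesssim\|H_0^{1/2}\Phi\|,\tag{18}$$

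$$\|(F_q-F_0)\Phi\|_{x,-}\lesssim y^{1/20}.\tag{19}$$

In (19), $\Phi$ is normalized, $\langle\bar H\rangle_\Phi\lesssim y$ and $\max(x,1/N)\le y\le1$. The appendix also deals with operator domains.

## 3. Orthogonality catastrophe

We show that the low lying states are coherent states of the $D_q$. For this the source $T_q$ must take nearly the same value in all of them. We obtain this property from a gap, and the gap from the same property at larger scales.

### 3.1 Infrared cutoff

For $1/N\le\sigma\le q_0$ and $0\le\tau\le\sigma$ we consider

$$H+\tau\mathcal N_\sigma,\qquad \mathcal N_\sigma=\sum_r\sum_{0<q\le\sigma}\frac{D_q^\dagger D_q}{n_q}.\tag{20}$$

Let $\bar H'$ be this operator minus its lowest eigenvalue, and $\mathcal S_\eta$ the spectral subspace $\bar H'\le\eta$. Since $\mathcal N_\sigma\Omega=0$, the added term raises the ground state energy by at most $C|U|$. Hence (11) and the lower bound in (10) hold for $\bar H'$.

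Put $\kappa_q=\tau$ for $q\le\sigma$, and $\kappa_q=0$ otherwise. If $q_0$ is small, (11) gives

$$\Gamma_q:=\bar H'+q(1-rv)+\frac{q^2}{2M}+\kappa_q\ \ge\ c_1(\bar H'+q+\kappa_q).\tag{21}$$

In particular $\|\Gamma_q^{-1}\chi\|\lesssim\|\chi\|_-/(q+\kappa_q)$. For any number $\alpha$, (14) becomes

$$\Gamma_q(D_q-\alpha)-(D_q-\alpha)\bar H'=-q\tilde T_q,\qquad \tilde T_q=T_q+\alpha\Big(1-rv+\frac q{2M}+\frac{\kappa_q}q\Big).$$

For $\Phi\in\mathcal S_\eta$ with $\eta\le c_1(q+\kappa_q)/2$, iteration yields the convergent series

$$(D_q-\alpha)\Phi=-q\sum_{l\ge0}\Gamma_q^{-l-1}\,\tilde T_q\,(\bar H')^l\Phi .\tag{22}$$

The same iteration controls $N_r$. Let $\Pi$ project on $N_r\ne0$. By (11), $\Pi\bar H'\Pi\ge cW\Pi$, and

$$(\Pi\bar H'\Pi)N_r-N_r\bar H'=U\Pi[\rho,N_r],\qquad \|[\rho,N_r]\Phi\|_-\lesssim\|\Phi\|_+ .$$

Together with (18) we obtain, for $\Phi\in\mathcal S_\eta$ and $\eta$ below a constant $\eta_0$,

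$$\|N_r\Phi\|\lesssim|U|\,\|\Phi\|,\qquad \|T_q\Phi\|_{x,-}\lesssim(\eta+|U|)^{1/2}\|\Phi\| .\tag{23}$$

Apply (22) with $\alpha=0$ to a ground state of (20). Each band contributes at most $C|U|x^2/(x+\tau)^2$ to $\langle\mathcal N_\sigma\rangle$, so that $\langle\mathcal N_\sigma\rangle\lesssim|U|(1+\ln(\sigma/\tau))$. We integrate the Hellmann–Feynman formula over $\tau$. The lowest eigenvalue $E_\sigma$ of $H_\sigma=H+\sigma\mathcal N_\sigma$ then satisfies

$$0\le E_\sigma-E_N\lesssim|U|\sigma .\tag{24}$$

From now on $\tau=\sigma$ and $\bar H'=\bar H_\sigma=H_\sigma-E_\sigma$. Since the smallest $q$ is $2/N$, we have $H_{1/N}=H$.

### 3.2 Coherence of the low lying states

Let $V_N=\langle v\rangle_\Psi$ and $J_N=\langle U\rho\rangle_\Psi$, and define

$$t_r=\tfrac12\big[2E_N-J_N-QV_N+r(Q-MV_N)\big],\qquad \alpha_{r,q}=-\frac{q\,t_r}{q(1-rV_N)+\kappa_q}.\tag{25}$$

Equivalently, $t_r=\langle\tfrac12U\rho+H_0+\tfrac12(r-v)P\rangle_\Psi$. By (11), $t_r$, $\alpha_{r,q}$ and $V_N-Q/M$ are $O(U)$.

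We call $S(\sigma)$ the property

$$\pm(X-\langle X\rangle_\Psi)\le\sigma^{1/4}(1+\bar H/\sigma)\qquad\text{for }X=v\text{ and }X=U\rho .\tag{26}$$

By (10) and (11) the left side is at most $C(\bar H+|U|)$. Thus $S(\sigma)$ holds for $|U|\le\sigma\le\sigma_1$, where $\sigma_1$ is a small constant.

Changing $Q$ into $Q+\lambda_1$ and $U$ into $U(1+\lambda_2)$ adds $\lambda_1v+\lambda_2U\rho+\lambda_1^2/2M$ to $H$. Therefore $S(\sigma)$ implies

$$E_N(Q+\lambda_1,U(1+\lambda_2))\ge E_N+\lambda_1V_N+\lambda_2J_N-\sigma\qquad\text{for }|\lambda_1|+|\lambda_2|\le\sigma^{3/4}.\tag{27}$$

**Coherence estimate.** Suppose that $S(\sigma')$ holds for all $\sigma'\in[\sigma,\sigma_1]$. Put $y=\max(x,\sigma)$ and $c_2=\min(c_1/2,\eta_0)$. Then for normalized $\Phi\in\mathcal S_\eta$ with $\eta\le c_2y$,

$$\|(D_q-\alpha_{r,q})\Phi\|_x\lesssim\frac xy\,\min\big\{y^{1/20},(\eta+|U|)^{1/2}\big\}.\tag{28}$$

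*Proof.* In the band, $q+\kappa_q\ge y$. By (22) it suffices to bound $y\|\Gamma_q^{-1}\tilde T_q\Phi\|_x$ by the minimum, for all normalized $\Phi\in\mathcal S_\eta$. With our choice of $\alpha$,

$$\tilde T_q=\big[T_0-t_r-r\alpha_{r,q}(v-V_N)\big]+(F_q-F_0)+\Big[\frac q{2M}(N_r+\alpha_{r,q})+U(Y_q-Y_0)\Big].$$

The second bound in (28) follows from (23). For the first we may assume that $y$ is below any given constant. The last bracket contributes $O(y)$. The middle term is covered by (19), since $\langle\bar H\rangle_\Phi\lesssim y$ by (24).

It remains to treat the first bracket, which sends $\Phi$ to a vector $\chi$ with $\|\chi\|_-\lesssim1$. Let $\mathcal P$ project on $\mathcal S_{\sqrt y}$. By (21), $\|\Gamma_q^{-1}\chi\|^2\lesssim y^{-1}\langle\chi,(\bar H_\sigma+y)^{-1}\chi\rangle$, whence

$$y\|\Gamma_q^{-1}\chi\|\lesssim\|\mathcal P\chi\|+y^{1/4}\|\chi\|_- .\tag{29}$$

Put $\sigma'=y^{1/5}$. On $\mathcal S_{\sqrt y}$ we have $\langle\bar H\rangle\lesssim\sigma'$, and $S(\sigma')$ gives $\|\mathcal P(v-V_N)\mathcal P\|\lesssim\sigma'^{1/4}=y^{1/20}$.

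We obtain the same bound for $T_0-t_r$ by moving one Fermi point. For the species $r$ only, replace $h(k)$, $g(k)$ and the momentum $rk$ by $h(k+s)$, $g(k+s)$ and $r(k+s)$. Call the result $H^{(s)}$. Taylor's formula gives, in the sense of forms,

$$H^{(s)}=H+sT_0+O(s^2)\,(W+N_r^2).\tag{30}$$

The operators $P$ and $H_0$ change by at most $C|s|(|N_r|+H_0)$. For small $s$ the derivation of (10) therefore still applies, and the ground state of $H^{(s)}$ has no auxiliary hole.

Let $s=2\pi l/L$ with $l$ even. After relabelling the levels, $H^{(s)}$ describes $N+l$ fermions. Their Fermi sea has half width $k_s=1+s/2$ and moves with velocity $u=rs/2$. A Galilean transformation and a change of units give

$$\inf H^{(s)}=k_s^2\,E_{N+l}\Big(\frac{Q-Mu}{k_s},\frac U{k_s}\Big)+uQ-\frac{Mu^2}2 .\tag{31}$$

Choose $|s|$ comparable to a small multiple of $\sigma'^{3/4}$. By (17), replacing $N+l$ by $N$ costs $O(\sigma')$. We then apply (27) at the scale $\sigma'$, with

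$$\lambda_1=-(Q+rM)s/2+O(s^2),\qquad \lambda_2=-s/2+O(s^2).$$

The terms linear in $s$ add up to $st_r$, so that $H^{(s)}\ge E_N+st_r-C\sigma'$. Comparison with (30), for both signs of $s$, gives

$$\pm(T_0-t_r)\le\frac{\bar H+C\sigma'}{|s|}+C|s|(W+N_r^2).$$

By (23), $\|\mathcal P(T_0-t_r)\mathcal P\|\lesssim\sigma'^{1/4}$. This proves (28).

### 3.3 Induction on the cutoff

We keep the hypothesis of (28). Let $\Xi$ be the normalized coherent state with $N_\pm=0$, for which $B_q\Xi=\alpha_{r,q}\Xi$ if $q\le q_0$ and $B_q\Xi=0$ if $q>q_0$. Then

$$1-|\Xi\rangle\langle\Xi|\le N_+^2+\sum_{r,\,q\le q_0}\frac{(D_q-\alpha_{r,q})^\dagger(D_q-\alpha_{r,q})}{n_q}+\sum_{r,\,q>q_0}\frac{B_q^\dagger B_q}{n_q}.$$

By (13) the last sum is at most $CH_0/q_0$. For normalized $\Phi\in\mathcal S_\eta$ with $\eta\le c_2\sigma$, we use (23) and sum the square of (28) over the bands:

$$1-|\langle\Xi,\Phi\rangle|^2\lesssim(\eta+|U|)^{1/2}.\tag{32}$$

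If $|U|$ and $\sigma$ are below a constant $\sigma_2\le\min(\sigma_1,q_0)$, no vector of $\mathcal S_{c_2\sigma}$ can be orthogonal to $\Xi$. Hence $H_\sigma$ has a unique ground state $\Psi_\sigma$ and a gap of at least $c_2\sigma$.

We now deduce $S(\theta\sigma)$ for a small constant $\theta$. Let $X$ be $v$ or $U\rho$, and $X_\sigma$ its expectation in $\Psi_\sigma$. From (24) and (26),

$$\pm(X-X_\sigma)\le\sigma^{1/4}(4+\bar H_\sigma/\sigma).$$

Write a normalized vector as $z\Psi_\sigma+\Phi^\perp$, with $\Phi^\perp$ orthogonal to $\Psi_\sigma$. Put $\xi=\langle\Phi^\perp,\bar H_\sigma\Phi^\perp\rangle/\sigma$, so that $\xi\ge c_2\|\Phi^\perp\|^2$. In this vector $|\langle X-X_\sigma\rangle|\lesssim\sigma^{1/4}(\xi+\sqrt\xi)$. For $\lambda=\pm\sqrt\theta\,\sigma^{3/4}$ and small $\theta$ we obtain

$$\langle\bar H_\sigma+\lambda(X-X_\sigma)\rangle\ge\sigma\big[\xi-C\sqrt\theta(\xi+\sqrt\xi)\big]\ge-C\theta\sigma .$$

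Up to a constant, $H+\lambda X$ is again of the form (2), with a slightly different $Q$ or $U$. By (24), removing the cutoff lowers its ground state energy by at most $C|U|\sigma$. If $|U|\le\theta$, it follows that

$$\bar H+\lambda(X-X_\sigma)\ge-C\theta\sigma$$

for both signs of $\lambda$. The expectation in $\Psi$ gives $|X_\sigma-\langle X\rangle_\Psi|\le C\sqrt\theta\,\sigma^{1/4}$, and hence

$$\pm(X-\langle X\rangle_\Psi)\le C\sqrt\theta\,\sigma^{1/4}\Big(1+\frac{\bar H}{\theta\sigma}\Big).$$

The constant $C$ does not depend on $\theta$. We fix $\theta$ so that $C\sqrt\theta\le\theta^{1/4}$, and the last inequality is then $S(\theta\sigma)$.

We choose $U_0\le\theta\sigma_2$ and $N_0\ge1/\sigma_2$. Starting from the interval $[|U|,\sigma_1]$, induction gives $S(\sigma)$ for every $\sigma\in[1/N,\sigma_1]$. The estimates (27), (28) and (32) are now unconditional. The case $\sigma=1/N$ shows that $\Psi$ is nondegenerate.

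### 3.4 Overlap and exponent

Put $\alpha_r=-t_r/(1-rV_N)$ and $\beta_N=\alpha_+^2+\alpha_-^2=O(U^2)$. Let $\Pi_x$ project on the joint kernel of the $D_q-\alpha_{r,q}$ with $q\le x$. Then

$$\|\Pi_x\Omega\|^2=e^{-K(x)},\qquad K(x)=\sum_{r,\,q\le x}\frac{\alpha_{r,q}^2}{n_q}.$$

We have $\alpha_{r,q}=\alpha_r$ for $q>\sigma$, and $|\alpha_{r,q}|\lesssim|\alpha_r|q/\sigma$ for $q\le\sigma$. Therefore

$$K(q_0)=\beta_N\big[\ln(1/\sigma)+O(1)\big],\qquad K(q_0)-K(x)\le\beta_N\big[\ln(1/y)+O(1)\big].$$

The projectors of different modes commute, and $\Pi_{q_0}\Omega=e^{-K(q_0)/2}\Xi$ for a suitable phase of $\Xi$. Telescoping over the bands gives

$$\langle\Omega,\Psi_\sigma\rangle=e^{-K(q_0)/2}\langle\Xi,\Psi_\sigma\rangle+\sum_x\langle\Omega,(\Pi_x-\Pi_{2x})\Psi_\sigma\rangle .\tag{33}$$

Each term of the sum is at most $e^{-K(x)/2}\sum_r\|(D_q-\alpha_{r,q})\Psi_\sigma\|_x$. We use (28) with $\eta=0$, and bound the minimum by $y^{1/40}|U|^{1/4}$. Relative to $e^{-K(q_0)/2}$, the sum is then at most

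$$C|U|^{1/4}\sum_x\frac xy\,y^{1/40-\beta_N/2}\lesssim|U|^{1/4}.$$

The errors thus remain small compared with the overlap itself. By (32), for $1/N\le\sigma\le\sigma_2$,

$$|\langle\Omega,\Psi_\sigma\rangle|^2=\sigma^{\beta_N}\big(1+O(|U|^{1/4})\big).\tag{34}$$

We next take the thermodynamic limit. The limit $E$ exists by (17). Put $|\lambda|=|\lambda_1|+|\lambda_2|$. We combine (27) at $\sigma=|\lambda|^{4/3}$ with the upper bound given by the trial state $\Psi$. For $N^{-3/4}\le|\lambda|\le\sigma_1^{3/4}$ this gives

$$\big|E(Q+\lambda_1,U(1+\lambda_2))-E(Q,U)-\lambda_1V_N-\lambda_2J_N\big|\lesssim|\lambda|^{4/3}+N^{-1/5}.$$

Comparing two sizes $N'\ge N$ at $|\lambda|=N^{-3/20}$ shows that $V_N$ and $J_N$ converge at the rate $N^{-1/20}$. Letting $N\to\infty$ at fixed $\lambda$ shows that $E$ is differentiable, and that the limits are $\partial_QE$ and $U\partial_UE$.

By scaling, $\partial_{k_F}E=2E-Q\partial_QE-U\partial_UE$. Hence $\alpha_r\to\delta_r/\pi$ and $|\beta_N-\beta|\lesssim|U|N^{-1/20}$. We may therefore replace $\beta_N$ by $\beta$ in (34). The case $\sigma=1/N$ is (6).

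To obtain (5), write $\psi=\psi_p+\psi_h^\dagger$, where $\psi_p$ and $\psi_h$ annihilate particles and holes. Splitting the levels at $|k-1|=|U|^{1/2}$ and using $\langle H_0\rangle_\Psi\lesssim|U|$ gives $\|\psi_p\Psi\|+\|\psi_h\Psi\|\lesssim|U|^{1/4}$. Thus $\langle\rho\rangle_\Psi=1/\pi+O(|U|^{1/4})$.

Since $E_N\le Q^2/2M+U/\pi$, inequality (9) improves the kinetic bound to $\langle H_0+P^2\rangle_\Psi\lesssim|U|^{5/4}$. The expression for $t_r$ below (25) then gives $t_r=U/2\pi+O(|U|^{5/4})$, which is (5).

## 4. Spectral function

The same coherent cloud controls the spectral function. We prove the two bounds in (7) separately.

### 4.1 Upper bound

We take $\sigma=1/N$, and let $\Phi$ be normalized with $\bar H\le\omega$. Let $x_0$ be the smallest band edge not below $\max(\omega/c_2,1/N)$. If there is none, the bound is trivial.

Estimate (28) holds in every band with $x\ge x_0$. We repeat (33) using only the modes $q>x_0$. The projector on the coherent state of the modes in $(x_0,x]$ reduces the norm of $\Omega$ to at most $C(x_0/x)^{\beta_N/2}$. Therefore

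$$|\langle\Omega,\Phi\rangle|\lesssim x_0^{\beta_N/2}\Big(1+\sum_{x\ge x_0}x^{1/20-\beta_N/2}\Big)\lesssim(\omega+1/N)^{\beta/2}.$$

The supremum over $\Phi$ gives the upper bound. For $\omega>1$ the same bound holds trivially.

### 4.2 Lower bound

By (24), $\langle\bar H+\sigma\rangle\le2\sigma$ in $\Psi_\sigma$. From (34) and the Schwarz inequality, for any $R\ge1$,

$$\sigma^\beta\lesssim|\langle\Omega,\Psi_\sigma\rangle|^2\le2\sigma\langle\Omega,(\bar H+\sigma)^{-1}\Omega\rangle\le2I_N(R\sigma)+2\sigma\int_{\omega>R\sigma}\frac{dI_N(\omega)}\omega .$$

We integrate by parts and use the upper bound. Since $\beta<1/2$, the last term is at most $CR^{\beta-1}\sigma^\beta$. For a large constant $R$ it can be absorbed in the left side, and $I_N(R\sigma)\gtrsim\sigma^\beta$.

This proves the lower bound for $R/N\le\omega\le R\sigma_2$. For smaller $\omega$ we use $I_N\ge Z_N$ and (6), and for larger $\omega$ the monotonicity of $I_N$. The theorem is proved.

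Every thermodynamic limit of $A(Q,\cdot)$ therefore has no quasiparticle peak at threshold. It obeys the law $A\sim(\omega-E)^{\beta-1}$ in the integrated sense (7).

## 5. Conclusions

We have proved that, at weak coupling, one exponent governs both the orthogonality catastrophe and the threshold of the spectral function, for any finite mass and for a moving particle. It is the exponent of Ref. [14] for a free Fermi bath.

For $M=1$ and $Q=0$, McGuire's energy gives $\partial E/\partial k_F=(2k_F/\pi)\arctan(U/2k_F)$. Then (4) reduces to $\delta_\pm=-\arctan(U/2k_F)$, the result of Ref. [8].

At $Q=0$ and any finite mass, $\beta\simeq U^2/2\pi^2k_F^2$, half the value for a fixed particle. The mass independence proposed in Ref. [4] thus holds to leading order for a particle at rest. For a moving particle it fails already at that order, since (5) contains the velocity $Q/M$.

Our proof does not reach strong coupling or supersonic momenta, and the bound $U_0$ depends on $M$ and $Q_*$. It controls the integrated spectral function rather than its pointwise values. The absorption spectrum is not treated.

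## Appendix

We prove the estimates (17)–(19), then justify the operator manipulations.

### A. Removal of the soft levels

We need to compare sectors of different charge $n=N_++N_-$. For each $n$ and each integer $m\equiv n\pmod2$, take $H(Q-m)$ on the sector of charge $n$. We call the direct sum the extended space. There $H_0\ge w(P+m)$, so that (10) and the bound on $v$ in (11) hold with $P+m$ in place of $P$ and with energies measured from the infimum on this space.

Let $\eta$ be small, with $\eta\ge N^{-2/5}$. We call a level soft if $|k-1|<\eta$, and hard otherwise. Let $H^\eta$ be obtained by dropping the soft levels from $\psi$. The dropped part has norm $O(\sqrt\eta)$, so

$$\pm(H-H^\eta)\lesssim\sqrt\eta\,W .\tag{35}$$

Let $H'$ be either $H$ on the extended space, or $H^\eta$ on its subspace without soft excitations. With $e$ the infimum of $H'(Q)$, we claim that for all real $p$

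$$H'(Q-p)\ge e-(1-c)\,w(p).\tag{36}$$

Shifting $m$ by an even integer, we may take $|p|\le1$. For $|p|$ below a small constant $p_0$, (36) follows from

$$H'(Q-p)\ge H'(Q)-pv,\qquad \pm v\le1-c+C(H'(Q)-e).$$

For $|p|\ge p_0$ we apply (9) at the point $P+m+p$, and use $w(P+m+p)\le H_0+w(p)$. This gives $H'(Q-p)\ge Q^2/2M-(1-b)w(p)-C|U|$, which implies (36) for small $U$.

Let $e_N^\eta$ denote $e$ in the second case. The operator $H^\eta$ conserves the soft occupation numbers. A soft configuration changes the sector $(n,m)$ of the hard levels and shifts $Q$ by some $p$. Its energy $H_{\rm soft}$ is at least $w(p)$. By (36),

$$H^\eta\ge e_N^\eta+cH_{\rm soft}.$$

Conversely, a hard state of energy $e^\eta_N$ has $\langle W\rangle\lesssim1$. It therefore lies in a sector with $|n|,|m|\lesssim1/\eta$. We add the charges $(-n\pm m)/2$ on the soft levels nearest to the two Fermi points, which gives a trial state in the original sector. The added energy and the momentum mismatch are $O(1/\eta^2N)=O(\sqrt\eta)$. With (35) we conclude that

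$$|E_N-e_N^\eta|\lesssim\sqrt\eta,\qquad H_{\rm soft}\lesssim\bar H+\sqrt\eta\,(1+\bar H).\tag{37}$$

Taking $\eta=N^{-2/5}$ also shows that $H\ge E_N-CN^{-1/5}$ on the whole extended space.

### B. Proof of (17)

By comparing two sizes with their product, we may assume that $N'$ is a multiple of $N$. Choose $\eta\in(2\pi/L)\mathbb Z$ of order $N^{-2/5}$.

On the large ring, replace every hard $k$ by the nearest momentum of the small ring, in $h$, $g$ and $P$. Each level of the small ring then corresponds to a cell of $N'/N$ levels. Their normalized sum couples exactly like the level of the small ring. The orthogonal combinations are spectators, and by (36) they cannot lower the energy. The modified hard problem thus has ground state energy $e_N^\eta$.

The replacement changes $H_0$ by $O(H_0/\eta N)$ and $\psi$ by $O(1/N)$. It changes $P$ by $O(\nu/N)$, where $\nu$ is the number of excitations. In a ground state $\Phi$ of either hard problem,

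$$c\eta\langle\nu^3\rangle-C\langle\nu^2\rangle\le\langle\nu\Phi,(H'-e)\,\nu\Phi\rangle=-\tfrac12\langle[\nu,[\nu,H']]\rangle\lesssim1 .$$

Hence $\|\nu\Phi\|\lesssim1/\eta$. Using each ground state as a trial state for the other problem gives $|e_N^\eta-e_{N'}^\eta|\lesssim1/\eta N$. With (37) this proves (17).

### C. Proof of (18)

We call the core of $F_q$ the terms with $|k-q-1|\le6x$. For a level $k_0$ put

$$B_q^{k_0}=\sum_{k-q\ge k_0}c^\dagger_{r,k-q}c_{r,k}.$$

Apply (13) to states in which all levels below $k_0$ are filled. This gives

$$\frac{2\pi}L\sum_{q>0}B_q^{k_0\dagger}B_q^{k_0}\le\sum_{k\ge k_0}|k-1|\,a_{r,k}^\dagger a_{r,k}\lesssim H_0 .$$

The first inequality involves only the levels $k\ge k_0$, so it holds on all states.

In the core, $f_q(k)=(k-q-1)+q/2$. Summation by parts writes the core as $\sum_{k_0}(\mu_{k_0}+q\mu'_{k_0})B_q^{k_0}$. The coefficients do not depend on $q$, and $\sum|\mu_{k_0}|\lesssim x$, $\sum|\mu'_{k_0}|\lesssim1$. Therefore

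$$\|F_q^{\rm core}\Phi\|_x^2\lesssim x\,\|H_0^{1/2}\Phi\|^2 .\tag{38}$$

Every other term of $F_q$ moves one excitation between two levels on the same side of the Fermi point, and has $|f_q(k)|^2\lesssim|h(k)h(k-q)|$. Similarly $|f_0|\lesssim|h|$. These terms are bounded by means of the Schwarz inequality

$$\Big\|\sum_ja_j^\dagger\chi_j\Big\|_-^2\le\sum_j\frac{\|\chi_j\|^2}{|h_j|},\tag{39}$$

and (18) follows.

### D. Proof of (19)

We may assume $y$ small. The component of $\Phi$ with $\bar H>\sqrt y$ has $\|\cdot\|_+\lesssim y^{1/4}$ and is covered by (18). We may thus suppose that $\bar H\le\sqrt y$ on $\Phi$.

Take $\eta=C_0y^{1/5}$, with $C_0$ a large constant. The core contributes $O(\sqrt y)$ by (38). Consider next the terms of $F_0$, and the remaining terms of $F_q$, which create a soft excitation. By (39) and (37), used at $2\eta$, they contribute $O(\eta^{1/4})=O(y^{1/20})$.

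It remains to treat the hard terms. For an excitation $j=(r,k)$ of momentum $p_j$, with $|k-1|\ge\eta/2$, we have

$$a_j\bar H=R_j^{-1}a_j\pm UL^{-1/2}g(k)\,\psi^\#,\qquad R_j^{-1}=H(Q-p_j)+|h_j|-E_N .$$

Here $\psi^\#$ is $\psi$ for a particle and $\psi^\dagger$ for a hole. By (36) and the last statement of part A,

$$R_j^{-1}\ge c|h_j|-CN^{-1/5}\gtrsim|h_j| .$$

We also have $R_j^{-1}\ge c\big(H_0+(P+p_j)^2\big)-C$. It follows that $\|R_j^{1/2}g(k)\psi^\#\Phi\|\lesssim|h_j|^{-1/2}\|\Phi\|_+$. For holes this uses $|h_j|\lesssim1$ on the support of $g$, and the boundedness of $(1+H_0)^{-1/2}\psi^\dagger$.

Since $\sqrt y\ll\eta$, iteration as in (22) gives

$$a_j\Phi=\mp UL^{-1/2}g(k)\sum_{l\ge0}R_j^{l+1}\psi^\#\bar H^l\Phi .$$

Let $j'=(r,k\pm q)$. The difference $R_j^{-1}-R_{j'}^{-1}$ is $\pm q(Q-p_j-P)/M+O(q(1+|k|))$. The two lower bounds above give

$$\big\|R_j^{1/2}(R_j^{-1}-R_{j'}^{-1})R_{j'}^{1/2}\big\|\lesssim q/\eta .$$

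By the resolvent identity and the smoothness of $g$,

$$\|a_j\Phi\|\lesssim\frac{L^{-1/2}}{|h_j|},\qquad \|(a_{j'}-a_j)\Phi\|\lesssim\frac q\eta\,\frac{L^{-1/2}}{|h_j|}.$$

We group the hard terms of $F_q-F_0$ according to the excitation created. They take the form $\sum_j\pm a_j^\dagger\big(f'_ja_{j'}-f_0(k)a_j\big)$, with $|f'_j-f_0(k)|\lesssim q$ and $|f_0(k)|\lesssim|h_j|$. By (39) their squared norm on $\Phi$ is at most

$$\frac CL\sum_{j\ \rm hard}\Big(\frac{q^2}{\eta^2|h_j|}+\frac{q^2}{|h_j|^3}\Big)\lesssim\frac{q^2}{\eta^3}\lesssim y^{7/5}.$$

This completes the proof of (19).

### E. Domains

All Hamiltonians are defined as forms on the domain of $W^{1/2}$ and have discrete spectrum. At fixed $L$, the operators $B_q$, $B_q^\dagger$, $N_r$ and $\nu$ map this domain into the Hilbert space. Their commutators with $W$ and with the Hamiltonians are forms bounded by a multiple of $W$.

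Let $G$ be the real or imaginary part of one of these operators. By the commutator theorem [20], $e^{itG}$ preserves the form domain. For an eigenvector $\Phi$, the eigenvalue equation bounds $(e^{itG}-1)\Phi/t$ in $\|\cdot\|_+$ as $t\to0$. Hence $G\Phi$ lies in the form domain, and the commutator identities used above hold on the finite dimensional spectral subspaces to which they were applied. The constants in this argument depend on $L$, but they enter none of the estimates.
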